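\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\Mb}{\bar{M}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Lifting cyclic extensions by counting equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p$. Obus and
Wewers proved that a $\ZZ/p^n$-extension of $k[[t]]$ lifts to characteristic
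zero if its ramification breaks satisfy a numerical condition, and Pop deduced
from their theorem that the condition can be dropped. We give a short direct
proof of the unconditional statement. The deformations of the extension are
defined by so few equations that they cannot all lie in characteristic $p$.
\end{abstract}

\section{Introduction}

\subsection{The local lifting problem}

Fix an algebraically closed field $k$ of characteristic $p>0$. A Galois cover
of smooth projective curves over $k$ need not be the reduction of a Galois
cover in characteristic zero. Oort conjectured that a cyclic cover always is.
By the local-global principle (\cite{BM}, \cite{GM}), a cover lifts as soon as
its completions at the ramification points do, so the question is really one
about power series.

Call an integral extension of normal domains a \emph{$G$-extension} if the
extension of fraction fields is Galois with group $G$.

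\begin{prob}[The local lifting problem]\label{Pllp}
Given a finite group $G$ and a $G$-extension $k[[z]]/k[[t]]$, find a discrete
valuation ring $R$ of characteristic zero with residue field $k$, and a
$G$-extension $R[[z]]/R[[T]]$, such that $T$ reduces to $t$ and the action of
$G$ reduces to the given one.
\end{prob}

When this is possible, we say that the extension \emph{lifts over $R$}. The
\emph{local Oort conjecture} is the assertion that it is possible whenever $G$
is cyclic. It suffices to treat $G=\ZZ/p^n$ (\cite{Ob}, Proposition 6.3).

\subsection{Previously known results}

The case $n=1$ is due to Oort, Sekiguchi and Suwa (\cite{OSS}), and the case
$n=2$ to Green and Matignon (\cite{GM}). The main theorem of Obus and Wewers
(\cite{OW}, Theorem 1.4) says that a $\ZZ/p^n$-extension with upper
ramification breaks $(m_1,\ldots,m_n)$ lifts, provided that none of the
intervals
\[
 \left(\frac{m_i}{p}-m_{i-1},\ \
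 \frac{m_i}{m_i-m_{i-1}}\Bigl(\frac{m_i}{p}-m_{i-1}\Bigr)\right],
 \qquad 3\le i\le n-1,
\]
contains an integer. They construct a Kummer equation for the lift by induction
on $n$. Each step requires Kato's Swan conductors, the solution of a
differential equation in characteristic $p$, a minimization over a rigid
analytic family, and estimates for the positions of the branch points. Pop
(\cite{Pop}) then obtained the whole conjecture, by deforming an arbitrary
cyclic extension in characteristic $p$ into ones covered by that theorem.

The inductive method has since been developed further, most recently by Kalita
and Ray (\cite{KR}) for metacyclic groups and by Hayashi (\cite{Ha}) for
dihedral groups. We know of no earlier proof for general $n$ that does without
it.

\subsection{Main result}

We prove the following statement, which contains \cite{OW}, Theorem 1.4.

\begin{thm}\label{Tmain}
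Every $\ZZ/p^n$-extension $k[[z]]/k[[t]]$ lifts over a discrete valuation ring
that is finite over the ring of Witt vectors $W(k)$.
\end{thm}

The proof compares two numbers. Let $d$ be the exponent of the different, and
let $c=m_n+1$ be the conductor. The deformations of the map $z\mapsto t$,
Galois or not, depend on $d$ free parameters over $W(k)$. We show that the
Galois ones are cut out by $d-c$ equations, so they form a space of dimension
at least $c+1$. Artin-Schreier-Witt theory shows that the part of this space in
characteristic $p$ has dimension at most $c$. Hence the space has a point in
characteristic zero.

No Kummer theory, rigid geometry or global curve is involved, and there is no
induction along the tower of subextensions. Besides standard commutative
algebra, we use only the classical facts recalled in \S\ref{Switt}. In
particular, no case of the conjecture is assumed. On the other hand, the proof
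gives no bound on the ring over which the lift is defined.

\begin{rem}\label{Rcredit}
Several ingredients come from earlier work.
\begin{enumerate}
\item The closest in spirit is that of Bertin and M\'ezard (\cite{BM}), who
studied deformation rings of group actions on $k[[z]]$ and found their Krull
dimension for $G=\ZZ/p$.
\item Producing lifts by comparing a number of equations with the dimension of
a special fiber is a well-known strategy. See \cite{De} for K3 surfaces and
\cite{KW} for Galois representations.
\item The parameter count in Lemma \ref{Lparam} is a local form of the one made
for covers of the projective line by Pries and Zhu (\cite{PZ}) when $n=1$, and
by Dang and Hippold (\cite{DH}) in general.
\item The basis used in Lemma \ref{Lrank} is Sen's (\cite{Sen}). The idea of
lifting an automorphism of $k[[z]]$ arbitrarily and examining the periodic
points of the lift is Lubin's (\cite{Lu}). Lemma \ref{Lunfold} is the usual
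versal unfolding of a function of one variable.
\end{enumerate}
The step that appears to be new is the bound $d-c$ on the number of equations
(Theorem \ref{Teq}).
\end{rem}

\subsection{Outline of the paper}

In \S\ref{Switt} we collect the formulas for the conductor that we need. In
\S\ref{Scount} we define the deformation ring, state the two bounds, and deduce
Theorem \ref{Tmain} from them. The bounds are proved in \S\ref{Seq} and
\S\ref{Sdim}, which are independent of each other. One lemma of commutative
algebra is deferred to \S\ref{Stech}.

\subsection{Conventions}

A \emph{base ring} is a complete noetherian local $W(k)$-algebra $C$ with
residue field $k$. Its maximal ideal is $\m_C$, and the words ``lift'' and
``reduction'' refer to $C\to k$. Morphisms of base rings are local
$W(k)$-algebra homomorphisms. We write $C[z]_{<e}$ for the module of
polynomials of degree less than $e$. Automorphisms of $C[[z]]$ are $C$-linear.
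They preserve the maximal ideal, so they are given by substitution in $z$.

We use Krull's height theorem and the following facts freely.
\begin{enumerate}
\item (Weierstrass; see \cite{Bo}, VII, \S3.) Suppose that the reduction of
$f\in C[[z]]$ has order $e<\infty$. Then $f$ is not a zero divisor, $f$ is a
unit times a monic polynomial lifting $z^e$, and
$C[[z]]=fC[[z]]\oplus C[z]_{<e}$. If $e\geq 1$, then $C[[z]]$ is free over the
power series ring $C[[f]]$, with basis $1,z,\ldots,z^{e-1}$.
\item If a base ring $C$ is a domain, then its integral closure in a finite
extension of $\Frac C$ is finite over $C$ (\cite{Na}, \S32), and so is again a
base ring. If $C$ is a normal domain, then so is $C[[z]]$ (\cite{Bo}, V, \S1).
\end{enumerate}

\section{Conductors and Artin-Schreier-Witt theory}\label{Switt}

Let $\kappa$ be an algebraically closed field of characteristic $p$, and let
$\kappa[[z]]/\kappa[[t]]$ be a $G$-extension, where $G=\langle\sigma\rangle$
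has order $q=p^n>1$. For $g\in G$ put $i(g)=\ord_z(gz-z)$. This depends only on
the subgroup generated by $g$. The lower ramification breaks are
$l_j=i(\sigma^{p^{j-1}})-1$ for $1\le j\le n$, and the upper breaks are given by
\begin{equation}\label{Ebreaks}
 m_1=l_1,\qquad m_{j+1}-m_j=p^{-j}(l_{j+1}-l_j).
\end{equation}
The $m_j$ are integers, by the Hasse-Arf theorem. The \emph{conductor} is
$c=m_n+1$. If $d$ is the exponent of the different and $\tau\in G$ has order
$p$, then
\begin{equation}\label{Econd}
 d=\ord_z\Bigl(\frac{dt}{dz}\Bigr)=\sum_{g\ne1}i(g),\qquad\quad
 qc=i(\tau)+\sum_{g\neq 1}i(g).
\end{equation}
For all of this, see \cite{Se}, III, \S7 and IV. The last formula is IV, \S3,
Lemma 3, evaluated at $l_n$.

For any $\FF_p$-algebra $\Lambda$, Artin-Schreier-Witt theory identifies the
group of classes of $\ZZ/p^n$-torsors over $\Lambda$ with
$W_n(\Lambda)/\wp W_n(\Lambda)$, functorially in $\Lambda$. Here $W_n$ denotes
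Witt vectors of length $n$, and $\wp$ is Frobenius minus the identity. Call a
polynomial \emph{reduced} if each of its monomials has degree prime to $p$. If
$f_1,\ldots,f_n\in\kappa[t^{-1}]$ are reduced and not all zero, then the cyclic
extension of $\kappa((t))$ defined by $(f_1,\ldots,f_n)$ has conductor
\begin{equation}\label{Ewitt}
 1+\max\{\,p^{n-j}\deg f_j \mid f_j\neq0\,\}
\end{equation}
(\cite{Ga}, Theorem 1.1). Leading zero entries are allowed, since deleting them
changes neither the extension nor this number.

\begin{lem}\label{Lwitt}
Let $U_1,\ldots,U_s$ be subsets of an $\FF_p$-algebra $\Lambda$ such that
$\Lambda=\wp\Lambda+U_1+\cdots+U_s$. Then every class in
$W_n(\Lambda)/\wp W_n(\Lambda)$ contains a sum $w_1+\cdots+w_s$, where $w_i$
has all of its entries in $U_i$.
\end{lem}

\begin{proof}
Write the first entry of $w\in W_n(\Lambda)$ as $y^p-y+\sum u_i$ with
$u_i\in U_i$. Then
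\[
 w-\wp(y,0,\ldots,0)-\sum_i(u_i,0,\ldots,0)=(0,w')
\]
for some $w'\in W_{n-1}(\Lambda)$. The shift $w'\mapsto(0,w')$ is additive and
commutes with $\wp$, and $(u,0,\ldots,0)+(0,w')=(u,w')$ for all $u$ and $w'$.
So the lemma follows by induction on the length.
\end{proof}

\section{The dimension count}\label{Scount}

From now on we fix a $G$-extension $k[[z]]/k[[t]]$, where
$G=\langle\sigma\rangle$ has order $q=p^n>1$. We keep the notation of
\S\ref{Switt} for it, with $\tau=\sigma^{q/p}$. Liftability does not depend on
the choice of the uniformizer $t$, so we take
\[
 t=\prod_{g\in G}gz .
\]

\begin{lem}\label{Lunfold}
Let $C$ be a base ring, and let $F,T\in C[[z]]$ be lifts of $t$. There is a
unique lift $u\in C[[z]]$ of $z$ such that $F(u)-T\in C[z]_{<d}$.
\end{lem}

\begin{proof}
Modulo $\m_C$ the solution is $u=z$. Suppose that $u$ is a solution modulo
$\m_C^j$, with $j\geq1$. If $v$ has coefficients in $\m_C^j$, then
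\[
 F(u+v)\equiv F(u)+\frac{dt}{dz}\,v\pmod{\m_C^{j+1}}.
\]
Since $dt/dz$ is $z^d$ times a unit, exactly one $v$ modulo $\m_C^{j+1}$
cancels the terms of degree $\geq d$ in $F(u)-T$. Now pass to the limit.
\end{proof}

\begin{defn}
A \emph{deformation} over a base ring $C$ is a pair $(T,\sigma)$, consisting of
a lift $T\in C[[z]]$ of $t$ and an automorphism of $C[[z]]$ lifting $\sigma$
(and denoted by the same letter), such that $\sigma T=T$.
\end{defn}

\begin{lem}\label{Linv}
If $(T,\sigma)$ is a deformation over $C$, then $\sigma$ has order $q$, and its
ring of invariants is $C[[T]]$. In particular, if $C$ is a normal domain, then
$C[[z]]/C[[T]]$ is a $G$-extension.
\end{lem}

\begin{proof}
The series $u=\sigma^qz$ lifts $z$ and satisfies $T(u)=T$, so $u=z$ by Lemma
\ref{Lunfold}. Thus $G$ acts on $C[[z]]$. Let $f=\sum_{j<q}f_jz^j$ be
invariant, where $f_j\in C[[T]]$. The polynomial $\sum_{j<q} f_jX^j-f$ vanishes
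at the $q$ elements $gz$. Their differences have nonzero reduction, so their
Vandermonde determinant is not a zero divisor. Hence the polynomial is zero,
and $f=f_0$.
\end{proof}

Choose lifts $T_0,s_0\in W(k)[[z]]$ of $t$ and $\sigma z$, and put
\[
 S=W(k)[[a_0,\ldots,a_{d-1}]],\qquad T=T_0+\sum_{j<d}a_jz^j\in S[[z]].
\]
The series $F=T(s_0)$ is another lift of $t$. Let $u$ be given by Lemma
\ref{Lunfold}, and lift $\sigma$ to the automorphism $z\mapsto s_0(u)$ of
$S[[z]]$. This lift need not have finite order. By construction,
\[
 r:=\sigma T-T
\]
lies in $S[z]_{<d}$ and has reduction zero. Let $I\subseteq\m_S$ be the ideal
generated by the $d$ coefficients of $r$, and put
\[
 A=S/I .
\]
Then $(T,\sigma)$ induces a deformation over $A$, and hence over any base ring
that receives a morphism from $A$. Our two bounds are the following.

\begin{thm}\label{Teq}
The ideal $I$ can be generated by $d-c$ elements.
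\end{thm}

\begin{thm}\label{Tdim}
The ring $A/pA$ has dimension at most $c$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Since $\dim S=d+1$, Theorem \ref{Teq} gives $\dim A\geq c+1$. By Theorem
\ref{Tdim} there are $x_1,\ldots,x_c\in\m_A$ such that $A/(p,x_1,\ldots,x_c)$
has finite length. The ring $A'=A/(x_1,\ldots,x_c)$ is then finite over $W(k)$,
and $\dim A'\geq1$. Choose a prime $\fp$ of $A'$ that is not maximal. It does
not contain $p$, because $A'/pA'$ has finite length. So the normalization $R$
of $A'/\fp$ is a discrete valuation ring of characteristic zero, finite over
$W(k)$. The morphism $A\to R$ gives a deformation over $R$. By Lemma
\ref{Linv}, it solves Problem \ref{Pllp}.
\end{proof}

\begin{rem}
The two theorems show that $p$ and the $d-c$ generators of $I$ form a regular
sequence in $S$. So $A$ is a complete intersection, flat over $W(k)$ and of
relative dimension $c$.
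\end{rem}

\section{Proof of Theorem \ref{Teq}}\label{Seq}

We find relations among the coefficients of $r$ by restricting $r$ to the
points whose period under $\sigma$ divides $q/p$. Write $\tau=\sigma^{q/p}$ on
$S[[z]]$ as well, and put
\[
 M=S[[z]]/(\tau z-z).
\]
For every $f\in S[[z]]$, the series $\tau f-f$ is divisible by $\tau z-z$.
Taking $f=\sigma z$, we see that $\sigma$ preserves the ideal $(\tau z-z)$. So
$\sigma$ acts on $M$, and $\tau$ acts trivially. The $S$-module $M$ is free
with basis $1,z,\ldots,z^{l_n}$, and its reduction is
$\Mb=k[[z]]/(z^{l_n+1})$.

\begin{lem}\label{Lnorm}
The image of $r$ in $M$ lies in $I\cdot(\sigma-1)M$.
\end{lem}

\begin{proof}
The series $N=\prod_{j=0}^{q-1}\sigma^jz\in S[[z]]$ lifts $t$, and
$\sigma N-N$ is divisible by $\sigma^qz-z$. Now $\sigma^q$ acts trivially on
$M$, and also on $A[[z]]$ by Lemma \ref{Linv}. So $N$ becomes invariant in both
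of these rings.

In particular, $(N,\sigma)$ is a deformation over $A$. By Lemma \ref{Linv}, the
invariant element $T$ of $A[[z]]$ is a power series in $N$. Lifting its
coefficients to $S$, we obtain
\[
 T=\psi(N)+h,\qquad \psi\in S[[X]],\quad h\in I\cdot S[[z]].
\]
As $\psi(\sigma N)-\psi(N)$ is divisible by $\sigma N-N$, it vanishes in $M$.
Therefore $r=(\sigma-1)h$ in $M$.
\end{proof}

\begin{lem}\label{Lrank}
The endomorphism $\sigma-1$ of $\Mb$ has rank at most $l_n-m_n$.
\end{lem}

\begin{proof}
The series $z_\mu=\prod_{i=0}^{\mu-1}\sigma^iz\in k[[z]]$ has order $\mu$, so
$z_0=1,z_1,\ldots,z_{l_n}$ is a basis of $\Mb$. We have
\[
 (\sigma-1)z_\mu=z_\mu\cdot\frac{\sigma^\mu z-z}{z}.
\]
This is zero if $q\mid\mu$. Otherwise, let $p^{j-1}$ be the exact power of $p$
dividing $\mu$. Then $(\sigma-1)z_\mu$ has order $\mu+l_j$, so it vanishes in
$\Mb$ unless $\mu\le l_n-l_j$. By \eqref{Ebreaks} and the Hasse-Arf theorem,
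$p^j$ divides $l_n-l_j$. For a given $j$, the number of such $\mu$ is therefore
$(p^{1-j}-p^{-j})(l_n-l_j)$. So the rank is at most
\begin{align*}
 \sum_{j=1}^{n-1}(p^{1-j}-p^{-j})(l_n-l_j)
 &=\sum_{i=1}^{n-1}(1-p^{-i})(l_{i+1}-l_i)\\
 &=(l_n-l_1)-(m_n-m_1)=l_n-m_n. \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Teq}]
By \eqref{Econd} we have $d\geq i(\tau)=l_n+1$, so the natural map
$S[z]_{<d}\to M$ is surjective. Splitting it gives an isomorphism
\[
 S[z]_{<d}\cong S^{\,d-l_n-1}\oplus M .
\]
Let $r$ correspond to $(r',r'')$. The coordinates of $r'$ and $r''$ together
generate $I$.

Put $e=l_n-m_n$. By Lemma \ref{Lrank}, there are $v_1,\ldots,v_e\in M$ with
$(\sigma-1)M\subseteq\sum Sv_i+\m_SM$. By Lemma \ref{Lnorm}, there are then
$y_1,\ldots,y_e\in I$ with
\[
 r''\equiv y_1v_1+\cdots+y_ev_e\pmod{\m_SIM}.
\]
Let $J\subseteq I$ be generated by the $y_i$ and the coordinates of $r'$. Then
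$I=J+\m_SI$, so $I=J$ by Nakayama's lemma. The number of generators is
$(l_n-m_n)+(d-l_n-1)=d-c$.
\end{proof}

\section{Proof of Theorem \ref{Tdim}}\label{Sdim}

\subsection{Plan of the proof}

Let $\fp$ be a prime of $A$ containing $p$, and let $\Kb$ be an algebraic
closure of $\Frac(A/\fp)$. Let $K\subseteq\Kb$ be a finite extension of
$\Frac(A/\fp)$, and let $C$ be the integral closure of $A/\fp$ in $K$. Then $C$
is a base ring of the same dimension as $A/\fp$. We must show that
$\dim C\le c$, and we are free to enlarge $K$ along the way.

The morphism $A\to C$ gives a $G$-extension $C[[z]]/C[[T]]$ in characteristic
$p$. In \S\ref{Sbranch} we show that the conductors at its branch points add up
to $c$. In \S\ref{Sparam} we deduce that it is described by at most $c$
elements of $K$. In \S\ref{Srigid} we check that these elements determine the
$a_j$, which bounds the dimension.

\subsection{The branch points}\label{Sbranch}

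Put
\[
 \Phi=(\tau z-z)\prod_{g\ne1}(gz-z)\in C[[z]].
\]
By \eqref{Econd}, the reduction of $\Phi$ has order $qc$. After enlarging $K$,
we may assume that $\Phi$ is a unit times a product of $qc$ factors $z-\zeta$
with $\zeta\in\m_C$. The group $G$ acts on $\m_C$ by
$\zeta\mapsto(gz)(\zeta)$, and the zeros of $\Phi$ are the points whose
stabilizer $G_\zeta$ is nontrivial. Let $\BB\subseteq\m_C$ be the set of values
of $T$ at these zeros.

Let $\zeta$ be a zero of $\Phi$, and let $b=T(\zeta)$. The product
$\prod_g(gz-\zeta)$ lies in $C[[T]]$, reduces to $t$, and vanishes at $T=b$. It
is therefore a unit times $T-b$. So the points above $b$ form the orbit of
$\zeta$, and $T-b$ vanishes to order $|G_\zeta|$ at $\zeta$. Expanding power
series around $\zeta$ and $b$, we obtain a $G_\zeta$-extension
\[
 \Kb[[z-\zeta]]\,/\,\Kb[[T-b]].
\]
Up to isomorphism it depends only on $b$. Let $c_b$ be its conductor.

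\begin{lem}\label{Lsum}
We have $\sum_{b\in\BB}c_b=c$.
\end{lem}

\begin{proof}
The group $G_\zeta$ contains $\tau$, and the factors $gz-z$ with
$g\notin G_\zeta$ do not vanish at $\zeta$. So \eqref{Econd}, applied over
$\Kb$, says that $\Phi$ vanishes to order $|G_\zeta|\,c_b$ at $\zeta$. There
are $q/|G_\zeta|$ points above $b$, and they account for $qc_b$ of the $qc$
zeros of $\Phi$.
\end{proof}

\subsection{The parameters}\label{Sparam}

For $b\in\BB$, write $x_b=1/(T-b)$.

\begin{lem}\label{Lparam}
After enlarging $K$, the extension $\Frac C[[z]]/\Frac C[[T]]$ is defined by a
Witt vector $\sum_{b\in\BB}w_b$, where the entries of $w_b$ are reduced
polynomials in $K[x_b]$ having at most $c_b-1$ nonzero coefficients in total.
\end{lem}

\begin{proof}
Put $Q=\prod_{b\in\BB}(T-b)$ and $\Lambda=C[[T]][1/Q]$. The ring $C[[z]]$ is
the quotient of $C[[T]][X]$ by the polynomial $\prod_g(X-gz)$. Every factor
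$z-\zeta$ of $\Phi$ divides $Q$, so the differences of the roots $gz$ are units
in $C[[z]][1/Q]$. Hence $C[[z]][1/Q]$ is a $G$-torsor over $\Lambda$.

Let $U\subseteq\Lambda$ be the set of fractions $h/Q^i$ with $h\in C[T]$ and
$\deg h<\deg Q^i$. Weierstrass division gives $\Lambda=C[[T]]+U$, and Hensel's
lemma gives $\wp C[[T]]=C[[T]]$. By Lemma \ref{Lwitt}, the torsor is defined by
a Witt vector $w$ with entries in $U$. This remains true when $K$ is enlarged.

By partial fractions, $U$ lies in the ring
\[
 \Lambda'=\Kb\oplus\bigoplus_{b\in\BB}x_b\Kb[x_b]
\]
of rational functions over $\Kb$ that are regular at all points of the
projective line outside $\BB$. Modulo $\wp\Lambda'$, constants vanish and
$\gamma x_b^{pi}\equiv\gamma^{1/p}x_b^i$ for $\gamma\in\Kb$. So Lemma
\ref{Lwitt} applies again, and gives
\[
 w=\wp(y)+\sum_{b\in\BB}w_b ,
\]
where $y\in W_n(\Lambda')$ and the entries of $w_b$ are reduced polynomials in
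$x_b$. Only finitely many elements of $\Kb$ occur here. After enlarging $K$,
the identity holds over the subfield $K(T)$ of $\Frac C[[T]]$.

Now fix $b=T(\zeta)\in\BB$. The extension of $\Kb((T-b))$ defined by $w$ is
generated by a root of $\prod_g(X-gz)$, so it is $\Kb((z-\zeta))$. For
$b'\neq b$, the vector $w_{b'}$ has entries in $\Kb[[T-b]]$, over which every
$G$-torsor is trivial. So $w_b$ defines the same extension, whose conductor is
$c_b$. By \eqref{Ewitt}, if $x_b^i$ occurs in the $j$th entry of $w_b$, then
\[
 1\le p^{n-j}i\le c_b-1 .
\]
As $p\nmid i$, the integer $p^{n-j}i$ determines the pair $(i,j)$. So at most
$c_b-1$ pairs occur.
\end{proof}

We call the points $b\in\BB$ and the nonzero coefficients of the entries of the
$w_b$ the \emph{parameters}. They lie in $K$. By Lemmas \ref{Lsum} and
\ref{Lparam}, there are at most $c$ of them.

\subsection{Recovering the deformation}\label{Srigid}

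We again write $a_j$ for the image of $a_j$ in $C$. An injective morphism from
$C$ to a domain extends to fraction fields, so it can be evaluated on the
parameters.

\begin{lem}\label{Lrigid}
Let $\alpha,\beta:C\to C'$ be injective morphisms of base rings, where $C'$ is
a normal domain. If $\alpha$ and $\beta$ agree on the parameters, then
$\alpha(a_j)=\beta(a_j)$ for all $j$.
\end{lem}

\begin{proof}
Let $(T_\alpha,\sigma_\alpha)$ and $(T_\beta,\sigma_\beta)$ be the two induced
deformations over $C'$. The maps $X\mapsto T_\alpha$ and $X\mapsto T_\beta$
make $C'[[z]]$ into a $G$-extension of $C'[[X]]$ in two ways. These are the
base changes of $C[[z]]/C[[T]]$ along $\alpha$ and $\beta$, since
$1,z,\ldots,z^{q-1}$ is a basis in each case. By Lemma \ref{Lparam} and the
hypothesis, the two resulting extensions of $\Frac C'[[X]]$ are defined by the
same Witt vector, so they are isomorphic. An isomorphism between them respects
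the integral closures of $C'[[X]]$. It therefore restricts to an automorphism
$\theta$ of $C'[[z]]$ with $\theta T_\alpha=T_\beta$.

The reduction of $\theta$ fixes $t$, so it belongs to $G$. After composing
$\theta$ with a power of $\sigma_\beta$, we may assume that $u=\theta z$ lifts
$z$. Now both
\[
 T_\alpha(u)-T_\beta=0\qquad\text{and}\qquad
 T_\alpha(z)-T_\beta=\sum_{j<d}\bigl(\alpha(a_j)-\beta(a_j)\bigr)z^j
\]
lie in $C'[z]_{<d}$. The uniqueness in Lemma \ref{Lunfold} gives $u=z$, so
$T_\alpha=T_\beta$.
\end{proof}

For an algebra of finite type over $k$, one would now conclude by counting
transcendence degrees. The next lemma is the substitute for complete local
rings. Its proof is in \S\ref{Stech}.

\begin{lem}\label{Ldim}
Let $C$ be a base ring that is a domain of characteristic $p$. Let
$a_0,\ldots,a_{d-1}$ generate an $\m_C$-primary ideal, and let
$\phi_1,\ldots,\phi_s\in\Frac C$. Suppose that any two injective morphisms from
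$C$ to a base ring that is a normal domain agree on the $a_j$ whenever they
agree on the $\phi_i$. Then $\dim C\le s$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{Tdim}]
Since $p\in\fp$, the $a_j$ generate the maximal ideal of $A/\fp$. As $C$ is
finite over $A/\fp$, they generate an $\m_C$-primary ideal of $C$. By Lemma
\ref{Lrigid}, we may apply Lemma \ref{Ldim} with the parameters as the
$\phi_i$. Hence $\dim A/\fp=\dim C\le c$ for every prime $\fp$ containing $p$.
\end{proof}

\section{Proof of a technical result}\label{Stech}

\begin{proof}[Proof of Lemma \ref{Ldim}]
Put $e=\dim C$, and write $C=k[[X]]/\fa$ with $X=(X_1,\ldots,X_\nu)$. The local
ring $k[[X]]_{\fa}$ is regular of dimension $\nu-e$. Choose
$h_1,\ldots,h_{\nu-e}\in\fa$ generating its maximal ideal. Represent $\phi_i$
as $u_i/v_i$, with $u_i,v_i\in k[[X]]$ and $v_i\notin\fa$.

Let $Y$ be a second set of $\nu$ variables, and consider the $2(\nu-e)+s$
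series
\[
 h_j(X),\qquad h_j(Y),\qquad u_i(X)v_i(Y)-u_i(Y)v_i(X).
\]
They lie in the kernel of the map $k[[X,Y]]\to C$ that sends both $X$ and $Y$
to the class of $X$. This kernel is prime, so it contains a prime $\fq$ that is
minimal over these series. Put $E=k[[X,Y]]/\fq$. By Krull's height theorem,
\begin{equation}\label{Elower}
 \dim E\geq2\nu-2(\nu-e)-s=2e-s.
\end{equation}

The prime $\fq\cap k[[X]]$ is contained in $\fa$ and contains the $h_j$, so it
equals $\fa$. The same holds with $Y$ in place of $X$. Thus $X$ and $Y$ define
injective morphisms $\alpha,\beta:C\to E$, and these agree on the $\phi_i$.
Applying the hypothesis to the normalization of $E$, we get
$\alpha(a_j)=\beta(a_j)$ for all $j$.

Since the $a_j$ generate an $\m_C$-primary ideal, it follows that
$\alpha(\m_C)E$ and $\beta(\m_C)E$ have the same radical. Their sum is $\m_E$,
so this radical is $\m_E$. Hence $\alpha$ carries a system of parameters of $C$
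to $e$ elements generating an $\m_E$-primary ideal, and $\dim E\le e$.
Comparing with \eqref{Elower} gives $e\le s$.
\end{proof}

\end{document}
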